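\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\GG{{\mathbb G}_m}
\def\R{{\mathcal R}}
\def\K{{\mathcal K}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Gal}{Gal}

\title[Galois groups of fewnomial systems]{Galois groups and decompositions of fewnomial systems with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We describe the Galois group of a complex polynomial system with parameters and a bounded number of variables and monomials, with no assumption on its degrees or coefficients. Every composition factor is cyclic, alternating or of bounded order. We also show that every decomposition of such a system comes, up to bounded degree, from a monomial map.
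\end{abstract}

\maketitle

\section{Introduction}
Fix positive integers $n,s$ and variables $x=(x_1,\ldots,x_n)$. An \emph{$s$-nomial variety} is an irreducible component $X$ of the zero set in $(\CC^*)^n$ of Laurent polynomials that involve at most $s$ monomials altogether. A subfield of $\CC(X)$ is \emph{monomial} if it is generated over $\CC$ by monomials in $x$.

Let $L$ be a monomial subfield such that $D:=[\CC(X):L]$ is finite. We denote by $G\subset S_D$ the Galois group of this extension, by which we always mean that of the normal closure. It is the monodromy group of a generically finite monomial map on $X$.

\begin{example}
Take a system $f_1(t,y)=\cdots=f_k(t,y)=0$ with parameters $t$, and a component $X$ that is generically finite and dominant over the parameter space. For $L=\CC(t)$, the group $G$ records how the solutions are permuted when $t$ runs along loops. A \emph{generic} sparse system is the case in which every coefficient is a separate parameter.
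\end{example}

\begin{example}\label{vdm}
The generalized Vandermonde determinant $\det({\bf X}_i^{\gamma_j})_{i,j\le N}$ has at most $N!$ terms, whatever the exponents $\gamma_j\in\mathbb N^k$ are. As a polynomial in ${\bf X}_1$, it defines a hypersurface through the nodes ${\bf X}_2,\ldots,{\bf X}_N$. Let the coordinates of the nodes be monomials in a parameter $t$, and intersect $k$ such hypersurfaces. The resulting system has boundedly many monomials, but its coefficients are far from generic.
\end{example}

\begin{example}\label{three}
The equation $y^m-y=t$ has group $S_m$. The system $y^m=t$, $z^k=1+y$ has group $C_k\wr C_m$. Every finite group occurs for some $s$, since it is a Galois group over $\CC(t)$.
\end{example}

\begin{example}\label{char}
Over $\overline{\mathbb F}_q(t)$, the trinomial $y^{q+1}-ty+1$ has group $\mathrm{PSL}_2(q)$ (see Serre's appendix to \cite{Abh}).
\end{example}

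D'Andrea and Tabera \cite{DT} decided when the determinant of Example \ref{vdm} is irreducible. They showed that free nodes give generic coefficients, and then applied Bertini's Theorem. Genericity also underlies the Galois theory of sparse systems. Esterov \cite{Est} proved that a generic reduced irreducible system has symmetric Galois group, and classified the generic systems that are solvable by radicals. Esterov and Lang \cite{EL} treated one equation whose coefficients are generic sparse polynomials in the parameters. See \cite{BBBY} for recent work on subfamilies.

For arbitrary coefficients, Zannier \cite{Zan} and Fuchs and Zannier \cite{FZ} bounded the degree of $g$ when a univariate composite $g\circ h$ has few terms, apart from explicit exceptions. Fuchs, Mantova and Zannier \cite{FMZ} proved a Bertini Theorem for covers of bounded degree of a torus.

Our aim is to treat all systems, in any codimension and with all coefficients. The main result says that they are built from the three phenomena of Example \ref{three} in boundedly many steps.

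\begin{theorem}\label{main}
There is $B=B(n,s)$ with the following property. For all $X$ and $L$ as above, there are an integer $N\geq1$ and a tower of fields
\[L=L_0\subset L_1\subset\cdots\subset L_\ell=\CC(X)\big(x_1^{1/N},\ldots,x_n^{1/N}\big),\qquad \ell\le B,\]
in which every step satisfies one of these conditions:
\begin{itemize}
\item it has degree at most $B$,
\item it is generated by one radical,
\item it has some degree $m$, and Galois group $A_m$ or $S_m$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
There is $B=B(n,s)$ such that:
\begin{enumerate}
\item Every composition factor of $G$ is cyclic, alternating or of order at most $B$.
\item If $G$ is solvable, then $\CC(X)$ lies in a field obtained from $L$ by at most $B$ successive root extractions.
\item If $G$ is primitive and $D>B$, then $G$ is $A_D$, $S_D$ or cyclic of prime order.
\end{enumerate}
\end{corollary}

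Part (1) is the conclusion of the Guralnick--Thompson conjecture \cite{GT}, a theorem for covers of $\PP^1$ of bounded genus \cite{FM}. Here the genus is unbounded and the dimension is arbitrary. By Example \ref{char}, the statement fails in positive characteristic.

The second theorem describes all the intermediate fields. It extends the boundedness found in \cite{Zan,FZ} from one variable to arbitrary systems.

\begin{theorem}\label{decomp}
There is $B=B(n,s)$ with the following property. For every field $L\subset M\subset\CC(X)$, there are a field $M\subset M'\subset\CC(X)$ and a monomial subfield $M''\subset M'$ such that $[M':M]\le B$ and $[M':M'']\le B$.
\end{theorem}

The field $M'$ is needed because of examples like $\CC(y^{km}+y^{-km})\subset\CC(y^m+y^{-m})\subset\CC(y)$. Our proofs use ultraproducts, so they give no value for $B$. They also do not identify the steps of bounded degree. Theorem \ref{main} relies on the classification of finite simple groups, and Theorem \ref{decomp} does not.

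Section \ref{ax} supplies our substitute for Bertini's Theorem, a comparison of the degrees of different components. In Section \ref{disj} we deduce that fields generated by multiplicatively independent solutions are almost linearly disjoint. Section \ref{sec:proof} contains the proofs of Theorem \ref{main} and Corollary \ref{cor}, and Section \ref{sec:decomp} that of Theorem \ref{decomp}.

\section{Ax's Theorem and the degrees of the components}\label{ax}
We use the nonstandard language for fewnomials suggested by Fornasiero (see \cite[\S1]{FMZ}). Fix a nonprincipal ultrafilter on $\mathbb N$. An \emph{internal} object is the ultraproduct of a sequence of ordinary ones, and ordinary theorems apply to it termwise. Let $K$, ${}^*\ZZ$ and ${}^*\QQ$ be the ultrapowers of $\CC$, $\ZZ$ and $\QQ$.

A number is \emph{limited} if it is bounded by an ordinary integer. We write $a\lesssim b$ if $a\le kb$ for a limited $k$, and $a\asymp b$ if $a\lesssim b\lesssim a$. We write $a\ll b$ if $ka<b$ for all limited $k$.

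All dimensions of varieties are limited. Subvarieties of $\GG^n$, their function fields and polynomials in $x$ are internal. A monomial is $cx^a$ with $c\in K^*$ and $a\in{}^*\ZZ^n$. Polynomials in the auxiliary variables $Z_1,\ldots,Z_r$ are ordinary. The word ``algebraic'' and transcendence degrees also have their ordinary meaning, unless we say otherwise.

Let $w=(w_1,\ldots,w_r)$ be monomials. For a Laurent polynomial $p$ in $Z$, whose coefficients may involve $x$, put
\[\theta p:=\Big(x_l\frac{\partial\,p(w)}{\partial x_l}\Big)_{l\le n},\qquad \tau p:=\Big(w_i\frac{\partial p}{\partial Z_i}(w)\Big)_{i\le r}.\]
We start with a relative form of Ax's Theorem \cite{Ax}, proved by his method.

\begin{lemma}\label{axlemma}
Let $X\subset\GG^n$ be irreducible. Let $\R$ be a $K$-algebra of Laurent polynomials in $x$, not necessarily internal, that is stable under all the $x_l\partial/\partial x_l$. Let $E_0$ be the fraction field of its image in $K(X)$. Suppose that no $w^\alpha$ with $\alpha\in\ZZ^r\setminus\{0\}$ is algebraic over $E_0$.

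If $p_j\in\R[Z^{\pm1}]$ satisfy $p_j(w)|_X=0$, and $\gamma_j\in K(X)$, then on $X$
\[\sum_j\gamma_j\,\theta p_j=0\quad\Longrightarrow\quad\sum_j\gamma_j\,\tau p_j=0.\]
\end{lemma}

\begin{proof}
Localize $\R[Z^{\pm1}]$ at the kernel of $p\mapsto p(w)|_X$. We get a local ring $(S,P)$ with residue field $E=E_0(w)$. The $\theta_l$ and $\tau_i$ lift to commuting derivations of $S$, where $\theta_lZ_i=a_{il}Z_i$ and $a_i$ is the exponent of $w_i$. By linear algebra we may assume $\gamma_j\in E$. So we must show that the $E$-vector space
\[N:=\{\tau p\bmod P\ :\ p\in P,\ \theta p\equiv0\bmod P\}\subset E^r\]
is zero.

Consider the derivations $\partial=\sum\xi_l\theta_l$, with $\xi_l\in S$, that preserve $P$. If $p$ is as in the definition of $N$ and $\eta$ is one of the $\theta_l,\tau_i$, then
\[\eta\partial p=\partial\eta p+\sum_l\eta(\xi_l)\,\theta_lp\equiv\partial\eta p\pmod P.\]
Hence $\theta\partial p\equiv0$ and $\tau\partial p\equiv\partial\tau p$, so $N$ is stable under $\partial$. Therefore every such $\partial$ kills the entries of the reduced row echelon basis of $N$.

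An internal $K$-derivation $\partial'$ of $K(X)$ acts on $E$ as $\sum(\partial'x_l/x_l)\theta_l$, and this operator annihilates $P$. So it is a $K(X)$-linear combination of the derivations above. The entries of the echelon basis are thus killed by all the $\partial'$, and they lie in $K$.

If $N\ne0$, we obtain $0\neq\lambda=\tau p\in K^r$. Differentiating $p(w)=0$ gives $\sum\lambda_i\,dw_i/w_i=0$ in $\Omega_{E/E_0}$. By hypothesis, the $w_i$ have linearly independent divisors on a normal projective model of $E/E_0$. Taking residues gives $\lambda=0$, a contradiction.
\end{proof}

\begin{definition}
An irreducible $X\subset\GG^n$ is \emph{free} if no $x^a$ with $a\ne0$ is constant on $X$. A \emph{model} $(w,W)$ consists of monomials $w_1,\ldots,w_r$ whose exponents are linearly independent over the ordinary integers, and an ordinary irreducible $K$-variety $W\subset\GG^r$. A \emph{solution} of the model is a free $X\subset w^{-1}(W)$ with $\codim X=\codim W$.
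\end{definition}

Let $X$ be free, let $w$ be as in the definition, and let $W_X$ be the ordinary Zariski closure of $w(X)$. Lemma \ref{axlemma}, with $\R=K$, shows that the pullbacks of a minimal system of local equations of $W_X$ have independent differentials along $X$. Hence
\begin{equation}\label{axineq}
\codim W_X\le\codim X.
\end{equation}
If $X$ is a solution of $(w,W)$, it follows that $W_X=W$ and that $X$ is a component of $w^{-1}(W)$. So the solutions form an internal finite set.

Let $\dim X=d$ and $b=(b_1,\ldots,b_d)\in({}^*\ZZ^n)^d$. We denote by $\deg_X(b)$ the degree of $(x^{b_1},\ldots,x^{b_d}):X\to\GG^d$, which is $0$ if the map is not dominant.

\begin{theorem}\label{share}
If $X$ is a solution of a model, then for every $b$
\[\sum_{X'}\deg_{X'}(b)\lesssim\deg_X(b),\]
where $X'$ runs over all the solutions of that model.
\end{theorem}

The proof needs two ordinary statements over $\CC$. The first one is of a known type (compare \cite{CP}).

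\begin{lemma}\label{nadel}
Let $Y\subset\PP^n$ be an irreducible component, of dimension $\kappa$, of the zero set of some forms of degree $m$.
\begin{enumerate}
\item The forms of degree $nm$ that vanish on $Y$ generate its ideal at its generic point.
\item The Hilbert function satisfies $H_Y(nm+j)\ge\binom{j+\kappa}{\kappa}\deg Y$ for $j\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $Y\ne\PP^n$. Let $\mathfrak a$ be the ideal sheaf generated by the forms, and let $c\le n$ be its log canonical threshold at the generic point of $Y$. Near that point, the multiplier ideal $\mathcal J=\mathcal J(\mathfrak a^c)$ is the ideal of $Y$. Nadel vanishing \cite[\S9.4]{Laz} gives $H^i(\mathcal J(k))=0$ for $i>0$ and $k+n+1>cm$. So $\mathcal J$ is $nm$-regular, which proves (1).

The restriction of $\mathcal J$ to a general linear space $\Pi$ of codimension $\kappa$ is also $nm$-regular. The points of $Y\cap\Pi$ are isolated in its zero scheme, so there are $\deg Y$ forms of degree $nm$ that are independent on $Y\cap\Pi$. This set is a reduced fiber of a finite linear projection $Y\to\PP^\kappa$. Hence the forms are independent over the coordinate ring of $\PP^\kappa$, which proves (2).
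\end{proof}

\begin{lemma}\label{slice}
Let $X\subset(\CC^*)^n$ be free of dimension $d\ge2$.
\begin{enumerate}
\item $\deg_X$ extends to a continuous homogeneous function of degree $d$ on $(\mathbb R^n)^d$.
\item Let $b'=(b_2,\ldots,b_d)$ be integer vectors outside a certain proper Zariski closed set. Let $T'$ be a component of a very general fiber of $x^{b'}$ in the torus. Then $X\cap T'$ is a nonempty curve whose components are free in $T'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{ST}, $\deg_X(b)=\sum m_\sigma|\det(b|_\sigma)|$. Here $\sigma$ runs over the maximal cones of $\mathrm{Trop}(X)$ whose image under $b$ contains a fixed general point, and $m_\sigma$ is the multiplicity. Average over that point. We get a sum over all maximal cones, each weighted by the solid angle of $b(\sigma)$, and this is continuous in $b$.

For (2), translate the tangent spaces $T_p$ at the smooth points of $X$ to the origin. The closure $\mathcal T\subset\PP^{n-1}$ of their union is irreducible, of dimension at least $d-1$. It spans $\PP^{n-1}$, because residues show that the forms $dx_l/x_l$ are independent on a free variety. So $\mathcal T\cap b'^\perp$ spans $b'^\perp$ for general $b'$.

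The triples $(p,v,b')$ with $v\in\PP(T_p)\cap b'^\perp$ form an irreducible variety, and $b'$ has rank $d-1$ on $T_p$ at its general point. So, for general $b'$, the lines $T_p\cap b'^\perp$ at the points $p$ of rank $d-1$ span $b'^\perp$. If $x^a$ is algebraic over $\CC(x^{b'})$ on $X$, then $a$ vanishes on all these lines, and it lies in the span of $b'$. Any other $x^a$ is nonconstant on each component of a general fiber.
\end{proof}

\subsection*{Proof of Theorem \ref{share}}
We use induction on $r$. If $\codim W=0$, the torus is the only solution. Suppose then that $\codim W>0$. We first treat the case in which the given solution is a curve $C$.

\smallskip\noindent\emph{Step 1: a choice of coordinates.}
The function $\|a\|:=\deg_C(a)$ extends to a norm, since $C$ is free. Choose rational vectors $v_1,\ldots,v_n$ of norm one whose determinant is at least half of the supremum. By Cramer's rule, the coordinates of any $a$ in this basis are at most $2\|a\|$ in absolute value. Take an unlimited $N$ such that the $v_l/N$ generate a lattice containing ${}^*\ZZ^n$.

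Pull everything back by the corresponding isogeny, and replace $C$ by a component of its preimage. The components of the preimages of solutions are solutions. So the left side of the desired inequality is multiplied by at least the degree of the isogeny, and the right side by at most that degree. Writing $|a|$ for the maximum norm and $a_i$ for the exponent of $w_i$, we may therefore assume that, for some $e$,
\[\|a\|\asymp e|a|\ \text{ for all }a,\qquad\deg C\lesssim e\ \text{ in }\PP^n,\qquad \mu:=\max_i|a_i|\ \text{ is unlimited}.\]

\smallskip\noindent\emph{Step 2: the small monomials.}
The $\alpha\in\ZZ^r$ with $|\sum\alpha_ia_i|\ll \mu$ form a saturated subgroup of rank $r'<r$. After a change of basis, $w=(w',w'')$, where $w'$ corresponds to this subgroup. Let $W'\subset\GG^{r'}$ be the closure of the projection of $W$. Put $c:=\codim W'$ and $\kappa:=n-c$.

Take local equations $F_1,\ldots,F_c$ of $W'$ at its generic point. Complete them to local equations $F_1,\ldots,F_{n-1}$ of $W$, so that $F_{c+1},\ldots,F_{n-1}$ have independent gradients with respect to the last $r-r'$ variables.

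The $F_i(w)$ have independent differentials along $C$. So exactly one component $Y$ of $F_1(w')=\cdots=F_c(w')=0$ contains $C$. It has dimension $\kappa$, and it is a solution of $(w',W')$. The curve $C$ is a component of the intersection of $Y$ with $\kappa-1$ hypersurfaces of degree $\lesssim \mu$. The same holds, with the same hypersurfaces, for every solution $C'$ of $(w,W)$. So B\'ezout's inequality gives
\[\sum_{C'}\deg C'\lesssim \mu^{\kappa-1}\sum_{Y'}\deg Y',\]
where $Y'$ runs over the solutions of $(w',W')$.

The degree of a variety in $\PP^n$ is comparable to the sum of the degrees of its coordinate projections. By induction, the last sum is therefore $\lesssim\deg Y$. As $\deg_{C'}(b)\le n|b|\deg C'$, it remains to prove
\begin{equation}\label{goal}
\mu^{\kappa-1}\deg Y\lesssim e.
\end{equation}

\smallskip\noindent\emph{Step 3: a polynomial of degree $\ll\mu$ that vanishes on $C$ vanishes on $Y$.}
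Let $\R$ be the ring of Laurent polynomials all of whose exponents are $\ll \mu$, and let $E_0$ be as in Lemma \ref{axlemma}. The elements of $E_0$ have degree $\ll e\mu$ on $C$, and so do the functions algebraic over $E_0$. A nontrivial ordinary monomial in $w''$ has degree $\asymp e\mu$. So the lemma applies to $\R$ and $w''$, with $w'$ regarded as part of the coefficients.

If $q\in\R$ vanishes on $C$, then $\theta q=\sum_{i<n}\gamma_i\,\theta F_i$ on $C$. Since $\tau q=\tau F_1=\cdots=\tau F_c=0$, the lemma gives $\gamma_i=0$ for $i>c$. Clear the denominators of $F_1(w'),\ldots,F_c(w')$ to get polynomials $f_1,\ldots,f_c$ of degree at most $\delta$, where $1\le\delta\ll \mu$. We have shown that
\begin{equation}\label{minors}
\text{the $(c+1)$-minors of }(\theta f_1,\ldots,\theta f_c,\theta q)\text{ vanish on }C.
\end{equation}

Let $I_m$ be the space of polynomials of degree at most $m$ that vanish on $C$. Choose $m$ with $\delta\le m\ll \mu$ so that the local dimension of the zero set of $I_m$ along $C$ is minimal. Among the components of the zero set of $I_{2nm}$ that contain $C$, let $Y_0$ have the largest dimension. By minimality, $Y_0$ is also a component of the zero set of $I_m$. As $f_i\in I_m$, we have $Y_0\subset Y$.

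By Lemma \ref{nadel}(1), the conormal space of $Y_0$ is generically spanned by the differentials of polynomials $q\in I_{nm}$. For such $q$, the minors in \eqref{minors} belong to $I_{2nm}$, so they vanish on $Y_0$. The $df_i$ are independent along $Y_0\supset C$. Hence they span its conormal space, and $Y_0=Y$. The minimal dimension is thus $\kappa$, which proves the claim of this step.

\smallskip\noindent\emph{Step 4: counting polynomials.}
For $2n\delta\le m\ll \mu$, Step 3 and Lemma \ref{nadel}(2) give
\[\frac{(m/2)^\kappa}{\kappa!}\deg Y\le H_Y(m)\le H_C(m)\le m\deg C+1.\]
Consider the largest $m\le \mu$ for which the left end is at most the right end. It is not $\ll \mu$, for otherwise $2m$ would also qualify. This proves \eqref{goal}, and the theorem for curves.

\smallskip\noindent\emph{Step 5: higher dimension.}
Let $d\ge2$, and suppose that $\sum\deg_{X'}(b)>\nu\deg_X(b)$ with $\nu$ unlimited. By Lemma \ref{slice}(1), this inequality survives small rational perturbations and rescalings of $b$. So we may assume that Lemma \ref{slice}(2) holds for all the solutions.

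We may also assume that the span of $b'$ contains no nonzero ordinary integer combination of the $a_i$, since these combinations lie in an internal finite set. Finally we replace $b'$ by a basis of the saturated lattice that it spans, which divides both sides by the same index.

Now $(w|_{T'},W)$ is a model with the same $r$. The components of the curves $X'\cap T'$ are distinct solutions of it, and $\deg_{X'}(b)$ is the sum of the degrees of $x^{b_1}$ on the components of $X'\cap T'$. The case of curves, applied to a component of $X\cap T'$, gives a contradiction. \qed

\section{Multiplicative independence and linear disjointness}\label{disj}
From now on, $X$ and $L$ are the ultraproducts of a sequence of pairs as in the introduction, with $n$ and $s$ fixed. We assume $d:=\dim X\ge1$, the other case being trivial. Let $\overline L$ be the internal algebraic closure. For an internal subfield $M$, write $\Gal_M$ for the internal group $\Gal(\overline L/M)$.

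The group $V:=\overline L^*/K^*$, written additively, is a vector space over ${}^*\QQ$, and $\Gal_L$ acts on it. Let $\Lambda\subset V$ be the internal lattice of the monomials in $x$, and $U_X$ its span. Let $\Lambda_L\subset\Lambda$ consist of the monomials that lie in $L$.

By a \emph{subspace} we mean a ${}^*\QQ$-subspace of $V$ of limited dimension that contains $\Lambda_L$. A \emph{lattice in} $U$ is an internal lattice $\Gamma$ spanning $U$, and $K(\Gamma)$ is the internal field that it generates. A basis of $\Gamma$ is the generic point of a free variety of dimension $d$ in $\GG^{\dim U}$.

For an ordinary finitely generated group $A\subset V$, let $K\langle A\rangle$ be the ordinary field that it generates, and put
\[c(A):=\operatorname{rank}A-\trdeg_KK\langle A\rangle.\]
Such predimensions are familiar from the model theory of Ax's Theorem \cite{Poi,Zil}. The function $c$ is increasing, and
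\begin{equation}\label{super}
c(A+A')+c(A\cap A')\ge c(A)+c(A').
\end{equation}
By \eqref{axineq}, we have $c(A)\le\dim U-d$ whenever $A\subset U$.

\begin{definition}
A group $A\subset U$ is \emph{full} if $c(A)=\dim U-d$. A subspace is \emph{sparse} if it contains a full group, and a lattice in it is \emph{rich} if it contains one. Sparse subspaces $U_0\subsetneq U_1$ are \emph{consecutive} if there is no sparse subspace strictly between them.
\end{definition}

By \eqref{super}, sums and intersections of sparse subspaces are sparse, and sums of rich lattices are rich.

The subspace $U_X$ is sparse, and $\Lambda$ is rich. To see this, replace the torus by the smallest coset containing $X$, so that $X$ is free. Let $w$ be a basis of the ordinary group $A$ generated by the $s$ monomials. The equations of the system are pullbacks of elements of the ideal of $W_X$. So $X$ is locally cut out by $\codim W_X=c(A)$ equations, and $A$ is full.

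\begin{proposition}\label{indep}
Let $U_0\subset U_1$ be consecutive. Let $\Gamma_1$ be a rich lattice in $U_1$ such that $\Gamma_0:=\Gamma_1\cap U_0$ is rich. Let $\Omega$ be the orbit of $U_1$ under $\Gal_{K(\Gamma_0)}$. If $|\Omega|$ is unlimited, then any limited number of distinct members of $\Omega$ are linearly independent modulo $U_0$.
\end{proposition}

\begin{proof}
Let $\K$ be the ordinary algebraic closure of the ordinary field generated by $U_0$. For a tuple $v$ in $V$, let $c(v/U_0)$ be its $\ZZ$-rank modulo $U_0$ minus $\trdeg_\K\K(v)$. This equals $c(\langle v\rangle+A_0)-c(A_0)$ for all large finitely generated $A_0\subset U_0$. So its maximum over the tuples in a sparse $U\supset U_0$ is $\dim U/U_0$.

It follows that sparse subspaces which are linearly independent modulo $U_0$ are algebraically independent over $\K$. Otherwise, a union of tuples attaining the maxima would exceed the maximum for the sum.

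Put $e:=\dim U_1/U_0$. We claim that no $v\in U_1\setminus U_0$ lies in $\K$. Take a full $A\subset\Gamma_1$ such that $A_0:=A\cap U_0$ is full. Then $c(A/U_0)=e=c(A)-c(A_0)$, so $K\langle A\rangle$ and $\K$ are algebraically independent over $K\langle A_0\rangle$.

If $v\in\K$, then the maximality of $c(A/U_0)$ puts a nonzero multiple of $v$ in $A+U_0$. So some $a\in A\setminus U_0$ lies in $\K$, and it is algebraic over $K\langle A_0\rangle$. The subspace $U_0+{}^*\QQ a$ is sparse, so it equals $U_1$. Since $a$ has a limited number of conjugates, $|\Omega|$ is limited. This proves the claim. By algebraic independence, the claim also holds for a sum of independent members of $\Omega$.

Suppose now that $U^1,\ldots,U^k$ is a minimal dependent family in $\Omega$. Intersections of sparse subspaces are sparse, so $k\ge3$ and $U^k\subset U^1+U''$, where $U'':=U^2+\cdots+U^{k-1}$. Any two of $U^1,U'',U^k$ meet in $U_0$.

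Take $v_1,\ldots,v_p\in U^k$, independent over $\ZZ$ modulo $U_0$, with $c(v/U_0)=e$. Write $v_j=v_j'v_j''$ multiplicatively, with $v'_j\in U^1$ and $v''_j\in U''$. Both $v'$ and $v''$ are independent over $\ZZ$ modulo $U_0$. Let $W,W',W''\subset\GG^p$ be the loci of $v,v',v''$ over $\K$.

We have $\dim W'\ge p-e=\dim W$. Algebraic independence gives $W'\cdot W''\subset W$. So $W'y=W$ for all $y\in W''$, and $W''$ lies in a coset of the stabilizer of $W$. This stabilizer is a proper subgroup, since $e\ge1$. Hence a nontrivial monomial in $v''$ lies in $\K$, against the claim.
\end{proof}

\begin{theorem}\label{lindisj}
Keep $U_0,U_1,\Gamma_0,\Gamma_1$ as in Proposition \ref{indep}, with no assumption on $|\Omega|$. Let $U'$ be sparse with $U'\cap U_1=U_0$, and let $\Gamma'$ be a rich lattice in $U'$ with $\Gamma'\cap U_0=\Gamma_0$. Then
\[[K(\Gamma_1+\Gamma'):K(\Gamma')]\asymp[K(\Gamma_1):K(\Gamma_0)].\]
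\end{theorem}

\begin{proof}
Only the lower bound needs a proof. Choose full groups $A\subset\Gamma_1$ and $A'\subset\Gamma'$ that meet $U_0$ in the same full group $A_0$. Let $E,E',E_0$ be the ordinary fields that they generate. Let $E_0(u)$ be the algebraic closure of $E_0$ in $E$. The stabilizer $H$ of $u$ has limited index in $\Gal_{K(\Gamma_0)}$.

Let $y$ represent a basis of $\Gamma'$, and $z$ a basis of $\Gamma_1$ modulo $\Gamma_0$. Call $\sigma\in H$ \emph{admissible} if $\sigma U_1\not\subset U'$. In that case $\sigma U_1\cap U'=U_0$. We have
\begin{equation}\label{count}
\#\{\sigma z:\sigma\text{ admissible}\}\asymp[K(\Gamma_1):K(\Gamma_0)].
\end{equation}
Indeed, if $|\Omega|$ is limited, the $\sigma$ with $\sigma U_1=U_1$ suffice. Otherwise, at most $\dim U'$ members of $\Omega$ lie in $U'$, by Proposition \ref{indep}.

For admissible $\sigma$, let $X_\sigma$ be the free variety with generic point $(y,\sigma z)$. Let $w$ be monomials in $(y,z)$ that form a basis of $A+A'$, and let $W$ be their ordinary locus. Then $X_{\rm id}$ is a solution of $(w,W)$.

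Equality holds in \eqref{super} for $\sigma A$ and $A'$. So $\sigma E$ and $E'(u)$ are algebraically independent over $E_0(u)$. They are then linearly disjoint, because $\sigma E$ is regular over $E_0(u)$. Hence $\sigma|_E$ extends to an isomorphism $E\cdot E'\to\sigma E\cdot E'$ that fixes $E'$. So every $X_\sigma$ is a solution of the same model.

Apply Theorem \ref{share} to a dominant projection onto $d$ of the coordinates $y$. Its degree on $X_\sigma$ is a fixed number times the size of the orbit of $\sigma z$ under $\Gal_{K(\Gamma')}$. Different orbits give different varieties. So the number in \eqref{count} is $\lesssim$ the size of the orbit of $z$, which is $[K(\Gamma_1+\Gamma'):K(\Gamma')]$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}
We need one fact about permutation groups. It is close to the classification in \cite{KLM}, and we give a direct proof.

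\begin{proposition}\label{group}
Let $H$ be an internal primitive group on a set $\Delta$ of unlimited size $m$. Suppose that, for every $S\subset\Delta$ of limited size, all the orbits of its pointwise stabilizer $H_{(S)}$ on $\Delta\setminus S$ have size $\asymp m$. Then $H\supset A_m$.
\end{proposition}

\begin{proof}
The hypothesis gives $|H|>m^k$ for every limited $k$. It also shows that an internal $H_{(S)}$-invariant set of size $\ll m$ is contained in $S$. The O'Nan--Scott Theorem \cite{LPS} leaves four cases.

\smallskip\noindent\emph{$H$ has a regular normal subgroup.} Identify $\Delta$ with this subgroup. The stabilizer of $1,a,b$ fixes $ab$, a contradiction for suitable $a,b$.

\smallskip\noindent\emph{$H$ preserves a product structure $\Delta=\Sigma^j$, with $j\ge2$.} The neighbors of a point in the Hamming graph form an invariant set of size $\ll m$, a contradiction.

\smallskip\noindent\emph{$H$ is of simple diagonal type.} Its socle is $T^j$, with $m=|T|^{j-1}$ and $|H|\le|T|^{j+2}j!$. So $j$ is unlimited. The cosets of the elements with exactly one nontrivial coordinate form a set of size at most $j|T|\ll m$. It is invariant under the stabilizer of the trivial coset, a contradiction.

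\smallskip\noindent\emph{$H$ is almost simple.} By \cite{Lie} (see also \cite{Bur}), either $|H|<m^9$ or the action is standard. In a standard action, the socle $H_0$ is an alternating group acting on subsets or partitions, or a classical group acting on subspaces or pairs of subspaces of its natural module. For a symplectic group in characteristic two acting on the cosets of an orthogonal subgroup, one uses hyperplanes of the orthogonal module.

If $H_0=A_l$, then applying all the transpositions to a point gives an invariant set. So $m\lesssim l^2$, which leaves only the actions on points and on pairs. For pairs the set has size at most $2l\ll m$. Hence the action is the natural one.

Suppose that $H_0$ is classical, with a module of dimension $l$ over $\mathbb F_q$. For an absolute $\varepsilon>0$, its proper subgroups have index at least $q^{\varepsilon l}$, and its standard orbits on subspaces of dimension or codimension $j\le l/2$ have size at least $q^{\varepsilon jl}$ \cite[\S\S4.1, 5.2]{KL}. The lower bound on $|H|$ makes $l$ unlimited.

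The elements of $H_0$ induced by linear maps $g$ with $\operatorname{rank}(g-1)\le2$ generate $H_0$ and form a normal subset of $H$. Applying them to a point gives $m\lesssim q^{4l}$. So $j$ is limited. Replace the subspaces of codimension $j$ by their annihilators. Each $\delta\in\Delta$ then gives, equivariantly, a nonzero subspace $R_\delta$ of limited dimension in a module $\mathcal M$ with no fixed line. Here $\mathcal M$ is the given module, its dual or their sum.

Choose $0\ne v_\delta\in R_\delta$. For a large limited $k$ we have $\binom mk>|\mathcal M|$, so the $v_\delta$ have the same sum over two different $k$-subsets. Hence there is a limited set $S$ such that $R_S:=\sum_{\delta\in S}R_\delta$ meets $R_{\delta'}$ nontrivially for some $\delta'\notin S$. The set of all $\delta'$ with $R_{\delta'}\cap R_S\ne0$ is $H_{(S)}$-invariant. Every line has an orbit of size at least $q^{\varepsilon l}$, so this set has density at most $|R_S|\,|R_\delta|\,q^{-\varepsilon l}\ll1$. This is a contradiction.
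\end{proof}

We will also use the following remark. Let $\Gamma$ be a lattice in a subspace $U$, and let $M\supset L$ be an internal field such that $\Gal_M$ preserves $U$. The action on $U$ factors through an internal finite group of rational matrices. By Minkowski's bound, this group has limited order. Its kernel multiplies the representatives of $\Gamma$ by roots of unity. So the fixed field $M'$ of the kernel satisfies:
\begin{equation}\label{kummer}
[M':M]\lesssim1,\quad\text{and $M'K(\Gamma)$ is generated over $M'$ by $\dim U$ radicals.}
\end{equation}
If $M\subset K(\Gamma)$, then also $M'\subset K(\Gamma)$.

\smallskip
Suppose now that Theorem \ref{main} fails. Take a counterexample for each value of $B$, and form the ultraproduct. It is enough to build an internal tower of limited length whose steps are of the three kinds, with ``at most $B$'' read as ``limited''. By \L o\'s's Theorem, such a tower contradicts the choice of the sequence.

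Let $U_0$ be the smallest sparse subspace. Choose a chain of consecutive sparse subspaces
\[U_0\subset U_1\subset\cdots\subset U_h=U_X.\]
Choose $N$ so that all the lattices $\Gamma_i:=\frac1N\Lambda\cap U_i$ are rich. We refine the tower $L\subset K(\Gamma_0)\subset\cdots\subset K(\Gamma_h)$, whose last field is the required one.

The subspace $U_0$ is unique, so $\Gal_L$ preserves it, and \eqref{kummer} deals with the first step. For $i\ge1$, let $\Omega$ be the orbit of $U_i$ under $H:=\Gal_{K(\Gamma_{i-1})}$. Let $M\subset K(\Gamma_i)$ be the fixed field of the stabilizer of $U_i$ in $H$. Again \eqref{kummer} deals with $M\subset K(\Gamma_i)$. The extension $K(\Gamma_{i-1})\subset M$ has degree $|\Omega|$, so we may assume that this number is unlimited.

Let $\sigma_0U_i,\ldots,\sigma_kU_i$ be distinct members of $\Omega$, with $k\geq1$ limited. By Proposition \ref{indep}, Theorem \ref{lindisj} applies to $\sigma_0\Gamma_i$ and $\Gamma':=\sigma_1\Gamma_i+\cdots+\sigma_k\Gamma_i$. It says that the orbit under $\Gal_{K(\Gamma')}$ of a basis of $\sigma_0\Gamma_i$ has size comparable to its orbit under $H$. The latter orbit maps onto $\Omega$ with fibers of equal size. Hence the pointwise stabilizer of any limited subset of $\Omega$ has only orbits of size $\asymp|\Omega|$ on the complement.

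In particular, every block with more than one element has size $\asymp|\Omega|$. Let $\Delta$ be a minimal such block containing $U_i$, possibly $\Omega$ itself. Its stabilizer acts primitively on $\Delta$, so it induces the alternating or the symmetric group by Proposition \ref{group}. Let $M_\Delta$ be the fixed field of this stabilizer. Then $K(\Gamma_{i-1})\subset M_\Delta$ has limited degree, and $M_\Delta\subset M$ is of the third kind. \qed

\subsection*{Proof of Corollary \ref{cor}}
Let $G_i$ be the Galois group of $L_i/L_{i-1}$, and $\widetilde G_i$ that of $L_i/L$. The kernel of $\widetilde G_i\to\widetilde G_{i-1}$ is a subdirect product of copies of a normal subgroup of $G_i$. So every composition factor of $\widetilde G_\ell$ occurs in some $G_i$. Since $G$ is a quotient of $\widetilde G_\ell$, we get (1).

The kernel of $\widetilde G_\ell\to G$ is abelian. So if $G$ is solvable, then so is every $G_i$. Each step is then radical, or solvable of bounded degree, and (2) follows.

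For (3), take an ultraproduct with $G$ primitive and $D$ unlimited, and keep the notation of the proof above. Each field $K(\Lambda\cap U_i)$ is either $L$ or $K(X)$. Let $i$ be the first index for which it is $K(X)$. By primitivity, $U_i$ has either one or $D$ conjugates over $L$.

In the first case, the kernel of the action of $G$ on $U_i$ has limited index. It is a nontrivial normal subgroup, hence transitive. So the conjugates of each monomial of $\Lambda\cap U_i$ differ from it by roots of unity. The extension $K(X)/L$ is therefore abelian, and so cyclic of prime degree.

In the second case, $i\ge1$ and $K(\Gamma_{i-1})/L$ is abelian. The image of $\Gal_{K(\Gamma_{i-1})}$ in $G$ is normal with abelian quotient. If it is trivial, then $G$ is again cyclic of prime order. Otherwise it is transitive, so $|\Omega|=D$. Then $G$ has a section $A_m$ with $m\asymp D$, and $|G|>4^D$. By \cite{PS}, a primitive group of degree $D$ and order greater than $4^D$ contains $A_D$. \qed

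\section{The intermediate fields}\label{sec:decomp}
We keep the notation of Section \ref{disj}, and fix an internal field $L\subset M\subset K(X)$. Let us say that a sparse subspace $U$ \emph{captures} $M$ if $[MK(\Gamma):K(\Gamma)]$ is limited for some lattice $\Gamma$ in $U$. The same then holds for all larger lattices.

\begin{proposition}\label{capture}
If $U$ and $U'$ capture $M$, then so does $U\cap U'$.
\end{proposition}

\begin{proof}
Take a chain of consecutive sparse subspaces $U\cap U'=U_0\subset\cdots\subset U_h=U$. Enlarge the two lattices $\Gamma,\Gamma'$ so that $\Gamma'$ and all the $\Gamma_i:=\Gamma\cap U_i$ are rich, and $\Gamma'\cap U_0=\Gamma_0$. Apply Theorem \ref{lindisj} to $\Gamma_{i-1}\subset\Gamma_i$ and $\Gamma'+\Gamma_{i-1}$, and multiply over $i$. We get
\[[K(\Gamma+\Gamma'):K(\Gamma')]\asymp[K(\Gamma):K(\Gamma_0)].\]
Put $F:=MK(\Gamma)$ and $F':=MK(\Gamma')$. Then
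\[[F:MK(\Gamma_0)]\ge[FF':F']\asymp[K(\Gamma):K(\Gamma_0)]\asymp[F:K(\Gamma_0)].\]
So $[MK(\Gamma_0):K(\Gamma_0)]$ is limited.
\end{proof}

\subsection*{Proof of Theorem \ref{decomp}}
As before, it is enough to find $M'$ and $M''$ with limited degrees in an ultraproduct. All the conjugates of $U_X$ under $\Gal_M$ capture $M$. Their intersection $U$ is already the intersection of a limited number of them, so it captures $M$ by Proposition \ref{capture}. Let $\Gamma$ be a lattice in $U$ that witnesses this.

The group $\Gal_M$ preserves $U$. Let $M'$ be given by \eqref{kummer}. It lies in $K(X)$, because $U\subset U_X$. Let $\Gamma'\subset\Gamma$ consist of the elements whose representatives lie in $M'$. Kummer theory gives
\[[M'K(\Gamma):M']=[\Gamma:\Gamma']\ge[K(\Gamma):K(\Gamma')].\]
Hence $[M':K(\Gamma')]\le[M'K(\Gamma):K(\Gamma)]\lesssim1$.

It remains to remove the fractional exponents. Regard $X$ as a free variety in the torus with character lattice $\Lambda$. Since $K(\Lambda+\Gamma')=K(X)$, its preimage under the isogeny given by $\Lambda\subset\Lambda+\Gamma'$ has $[\Lambda+\Gamma':\Lambda]$ components, each birational to $X$. They are solutions of a single model, because $\Lambda$ is rich. By Theorem \ref{share}, their number is limited. So the monomial field $M'':=K(\Lambda\cap\Gamma')$ has limited index in $M'$. \qed

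\end{document}
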